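\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\begin{center}
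{\bf\Large Blanchfield pairings and twisted cup products of knots;\\ invariance under concordance}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $\Delta$ be an irreducible Alexander polynomial of degree at least four such that no quotient of two distinct roots is a root of unity. We prove that topologically concordant knots with polynomial $\Delta$ have isometric Blanchfield pairings once the leading coefficient is inverted. In particular, they are $S$-equivalent if $\Delta$ is monic. We also prove a Stallings theorem for these knots: for each odd prime $p$ not dividing the leading coefficient, the pro-$p$ completion of the commutator subgroup of the $0$-surgery group, with its outer $\Z$-action, is invariant under concordance. Hence so are the associated twisted cohomology rings. Nothing is assumed about the knots other than their polynomial, and the concordance is arbitrary.
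\end{abstract}

\begin{center}
{\bf Keywords}\\
Knot concordance, cup product, Blanchfield pairing, $S$-equivalence, pro-$p$ group
\end{center}

\tableofcontents

\section{Introduction}
Duality provides a knot with many multilinear forms. The classical ones are the pairings of Blanchfield \cite{Bla} and Milnor \cite{Mil}. More generally, a representation of the knot group gives bilinear and trilinear cup product forms on twisted first cohomology, which Nosaka \cite{N1,N2,N3} has related to quandle colorings of a diagram. The main use of such forms is in dimension four, so one wants to know how much of them a concordance preserves.

The usual answer is a Witt class. For knots of higher odd dimension this is the whole answer, by Levine's theorem \cite{Lev}. The finer obstructions for classical knots \cite{CG1,KL,COT} are again Witt classes, or signatures and discriminants derived from them. Links have concordance invariants of another kind: by Stallings' theorem \cite{Sta}, the nilpotent quotients of the link group are preserved up to isomorphism. For a knot these quotients are cyclic. The natural substitutes are the nilpotent quotients of the commutator subgroup, studied as knot invariants in \cite{N4}. But Stallings' theorem does not apply to them, since the Alexander module of a concordance can be much larger than those of its ends.

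Statements about isomorphism types have been obtained under ribbon hypotheses. See Gordon \cite{Gor} and Gilmer \cite{Gil} for ribbon concordances, and Casson--Gordon \cite{CG2} and Miyazaki \cite{Miy} for fibered homotopy ribbon knots. The trilinear invariant of Park and Powell \cite{PP} was likewise introduced as a ribbon obstruction.

\medskip

We prove such statements for arbitrary topological concordances between arbitrary knots, under a condition on their Alexander polynomial alone (Definition \ref{nondeg}). Theorem \ref{thmA} says that the Blanchfield pairing itself is preserved, away from the primes dividing the leading coefficient. Theorem \ref{thmB} is the analogue of Stallings' theorem. It implies that the twisted cohomology pairings associated with extensions of $\Z$ by finite $p$-groups are preserved up to isometry (Corollary \ref{corB}).

The idea is as follows. The Alexander module $A$ determines a second order Alexander module, which is a linear difference equation on the character torus of $A$. Reduce it modulo $p$ and complete at the trivial character. The result is the null correlation bundle on a punctured formal disc, whether or not the knot is fibered. We prove that this bundle has no subbundles, and deduce that the second order module has one distinguished composition factor. A Fox--Milnor argument matches the distinguished factors of concordant knots, and the singularity of the bundle recovers the lattice $A$. After twisting by representations of finite $p$-groups, the same factor recovers their $p$-adic group rings. A theorem of Roggenkamp and Scott \cite{RS} then recovers the groups.

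\medskip

Section 2 states the results, and Section 3 gives two examples. Section 4 contains the proofs.

\medskip\noindent
{\bf Notation.} Knots and manifolds are oriented, and concordances are topological and locally flat. We write $\pi'$ for the commutator subgroup of a group $\pi$, and $\Z_p$ for the $p$-adic integers. An element $a$ of an additive group is written $[a]$ in the group ring.

\section{Results; what a concordance preserves}
\subsection{Preliminary; the pro-$p$ monodromy}
Let $Y$ be the $0$-surgery on a knot in an integral homology sphere. Put $\pi=\pi_1(Y)$, and let $t\in\pi$ be a meridian, so that $\pi=\pi'\rtimes\langle t\rangle$. We denote the $N$-fold and infinite cyclic covers by $Y_N$ and $Y_\infty$. The Alexander module $A=H_1(Y_\infty;\Z)$ has no $\Z$-torsion \cite{Cro}, and is annihilated by the Alexander polynomial $\Delta\in\Z[t]$. We normalize $\Delta(0)\neq0$ and put $b=\deg\Delta$. Then $\Delta(0)$ is also the leading coefficient.

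Let $p$ be a prime not dividing $\Delta(0)$. Then $A\otimes\Z_{(p)}$ is free of rank $b$, and $H_j(Y_\infty;\F_p)$ has dimension $1,b,1,0$ for $j=0,1,2,3$. By Milnor duality \cite{Mil}, the cup product on $H^1(Y_\infty;\F_p)$ is non-singular. We let $\Sigma_p(Y)$ be the pro-$p$ completion of $\pi'$. It is a finitely generated pro-$p$ group with abelianization $A\otimes\Z_p$. Put
$$\Pi_p(Y):=\Sigma_p(Y)\rtimes\langle t\rangle .$$
For a fibered knot, this is the mapping torus of the monodromy acting on the pro-$p$ fundamental group of the closed fiber.

\begin{defn}\label{nondeg}
We call $\Delta$ {\it strongly irreducible} if it is irreducible over $\Q$, has degree $b\geq4$, and no quotient of two distinct roots is a root of unity.
\end{defn}

In this case no root of $\Delta$ is a root of unity, and every nonzero power of $t$ acts irreducibly on $A\otimes\Q$. An irreducible $\Delta$ with $b\ge4$ is strongly irreducible if, for instance, it has only one root of maximal modulus. Indeed, the Galois group can move any root to that one.

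\subsection{Statements of the main theorems}
Let $Y_0,Y_1$ be two manifolds as above, with Alexander modules $A_0,A_1$. A {\it homology cobordism} is a compact topological $4$-manifold $W$ with $\partial W=Y_0\sqcup-Y_1$, such that both inclusions are integral homology equivalences and the meridians $t_0,t_1$ are homologous in $W$. A concordance gives one by surgery along the annulus.

Assume that $Y_0$ and $Y_1$ have the same irreducible polynomial $\Delta$. The kernel of $(A_0\oplus A_1)\otimes\Q\to H_1(W_\infty;\Q)$ is a metabolizer for the difference of the rational Blanchfield pairings. Each $A_i\otimes\Q$ is a simple module with a non-singular pairing, so it meets this kernel trivially. Thus the two modules embed in $H_1(W_\infty;\Q)$ with the same image $\mathbf A$, and we obtain an isometry
$$\iota:A_0\otimes\Q\longrightarrow A_1\otimes\Q .$$
This much is classical. It leaves open the relative position of the lattices $A_0$ and $A_1$ in $\mathbf A$.

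\begin{thm}\label{thmA}
Let $W$ be a homology cobordism between $Y_0$ and $Y_1$, which have the same strongly irreducible Alexander polynomial $\Delta$. Then $\iota$ maps $A_0\otimes\Z[1/\Delta(0)]$ onto $A_1\otimes\Z[1/\Delta(0)]$. Hence the two Blanchfield pairings are isometric over $\Z[1/\Delta(0)][t^{\pm1}]$.
\end{thm}

\begin{cor}\label{corA}
Let $K$ be a knot whose Alexander polynomial is monic and strongly irreducible. Every knot $J$ that is concordant to $K$ and has $\deg\Delta_J\leq\deg\Delta_K$ is $S$-equivalent to $K$.
\end{cor}
\begin{proof}
The Fox--Milnor condition shows that $\Delta_K$ divides $\Delta_J$, so the two polynomials agree. Knots with isometric Blanchfield pairings are $S$-equivalent \cite{Tro}.
\end{proof}

The second theorem passes from the abelianization of $\pi'$ to its whole pro-$p$ completion.

\begin{thm}\label{thmB}
In the situation of Theorem \ref{thmA}, let $p$ be an odd prime not dividing $\Delta(0)$. Then there is an isomorphism of topological groups
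$$\Pi_p(Y_0)\cong\Pi_p(Y_1)$$
which commutes with the projections to $\Z$ and induces $\iota:A_0\otimes\Z_p\to A_1\otimes\Z_p$.
\end{thm}

\begin{cor}[See \S\ref{last} for the proof]\label{corB}
In the situation of Theorem \ref{thmB}, let $G\to\Z$ be an epimorphism whose kernel is a finite $p$-group. There is a bijection $f_0\leftrightarrow f_1$ between the sets of homomorphisms $f_i:\pi_1(Y_i)\to G$ over $\Z$ with the following property. For every finite $G$-module $M$ of $p$-power order there is an isomorphism
$$H^*(Y_0;f_0^*M)\cong H^*(Y_1;f_1^*M).$$
These isomorphisms are natural in $M$ and preserve cup products. For trivial $M$ they preserve evaluation on the fundamental class and on the class of a capped Seifert surface.
\end{cor}

To compare with \cite{N1,N3}, let $E_i\subset Y_i$ be the knot exterior. Suppose that $1-f_i(t_i)$ is invertible on $M$. This condition does not depend on $i$, since the kernel of $G\to\Z$ acts trivially on the composition factors of $M$. Then $H^1(E_i,\partial E_i;M)=H^1(Y_i;M)$ by excision. So, for these coefficients, the bilinear form of \cite{N1} and the triple cup product form of \cite{N3} are isometric for the two knots.

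\begin{rem}
Some hypothesis on $\Delta$ is needed. The square knot and $8_{20}$ are slice and have the same polynomial, but their Alexander modules differ. Some completion is also needed, since a connected sum with a knot of polynomial one changes $\pi'$ but not the topological concordance class. We do not know whether Theorem \ref{thmB} holds for $p=2$, or whether its isomorphism can be chosen to send $t_0$ to $t_1$.
\end{rem}

\section{Examples}
\begin{exa}[The knot $9_{48}$]
The polynomial $t^4-7t^3+11t^2-7t+1$ of $9_{48}$ is irreducible and has exactly one root outside the unit circle. By Corollary \ref{corA}, every knot of genus two concordant to $9_{48}$ is $S$-equivalent to it, and so is every concordant knot with the same polynomial. The double branched cover of $9_{48}$ has first homology $\Z/3\oplus\Z/9$. Hence all these knots have $27$ Fox $3$-colorings, unknotting number at least two, and bridge index at least three.
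\end{exa}

$S$-equivalent knots need not be concordant \cite{Liv}. The next example shows that Theorem \ref{thmB} also sees beyond $S$-equivalence. It uses a Borromean modification, as in \cite{PP}.

\begin{exa}[A triple cup product]
Let
$$\Delta=t^6-4t^5-6t^4+17t^3-6t^2-4t+1 .$$
In the variable $z=t+t^{-1}$ this is the irreducible cubic $z^3-4z^2-9z+25$, which has one root in each of $(-3,-2)$, $(-2,2)$ and $(4,5)$. It follows that $\Delta$ is irreducible with one root of maximal modulus. Modulo $11$ it has the simple roots $2,8,9$, whose product is $1$.

For a knot with this polynomial, let $u_\lambda$ generate the one-dimensional space $H^1(Y;\F_{11}(\lambda))$, where $t$ acts on $\F_{11}(\lambda)$ by $\lambda$. Put
$$\tau=\langle u_2\smile u_8\smile u_9,[Y]\rangle\in\F_{11}.$$
By Corollary \ref{corB}, no such knot with $\tau=0$ is concordant to one with $\tau\ne0$.

Both cases occur in every $S$-equivalence class with polynomial $\Delta$. Choose three loops in $\pi'$ dual to the $u_\lambda$. Realize them as the leaves of a $Y$-graph in the knot exterior which is trivial in $S^3$. Borromean surgery on this graph gives an $S$-equivalent knot in $S^3$ \cite{GR}. The removed and the inserted pieces glue up to a $3$-torus, on which the local systems are trivial and the $u_\lambda$ form a basis of $H^1$. So each such surgery changes $\tau$ by $\pm1$, with a sign of our choice.
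\end{exa}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}
The first two subsections are algebraic. In \S\ref{single} we study one $3$-manifold, and the cobordism enters in \S\ref{cob}.

\subsection{Preliminary; the null correlation bundle}
Let $k$ be a field, $b\geq4$ an even integer, and $\omega$ the standard symplectic form on $k^b$. Let $U$ be the punctured spectrum of $k[[x_1,\dots,x_b]]$, and $\m$ the maximal ideal. The vector $x=(x_1,\dots,x_b)$ defines subbundles $\langle x\rangle\subset x^\perp\subset\cO_U^b$. We put
$$\cN:=x^\perp/\langle x\rangle .$$
This is the pull-back of the null correlation bundle $\cN_0$ on $\mathbb P^{b-1}$; see \cite{OSS}. Splitting problems on projective space itself can be treated by Chern classes, as in \cite{GHS}. A subbundle of $\cN$ need not be homogeneous, so we use local intersection numbers instead.

\begin{prop}\label{null}
{\rm(a)} The bundle $\cN$ has no subbundle of rank $r$ with $0<r<b-2$.

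{\rm(b)} If $\psi\in\End(\cN)$ and $n\geq2$, then $\psi^n$ is not multiplication by an element of $\m\setminus\m^2$.
\end{prop}
\begin{proof}
We may assume that $k$ is algebraically closed.

(a) Suppose otherwise. We obtain a subbundle $\langle x\rangle\subset\cE\subset x^\perp$ of rank $e=r+1$, with $2\le e\le b-2$. Put $\cQ=\cO^b/\cE$ and $q=b-e$. Line bundles on $U$ are trivial, so $\cE$ has a Pl\"ucker vector $w\in\bigwedge^ek[[x]]^b$ without zeros on $U$. It satisfies the Pl\"ucker relations, $x\wedge w=0$, and its contraction with $\omega(x,\cdot)$ is zero. The equation $x\wedge w=0$ forces $w(0)=0$.

By Artin approximation \cite{Art} for these equations, we may assume that $w$ is regular on a smooth affine variety $S$, that $x:S\to\mathbb A^b$ is \'etale, and that $x$ and $w$ vanish exactly at one point $o$. We shrink $S$ around $o$ when needed.

\smallskip
{\it Step 1; a smooth degeneracy locus.} Choose $v\in k^b$ and a linear form $h$ with $h(v)=1$. In $S\setminus o$, let $Z_1$ be the zero scheme of $v\in\Gamma(\cQ)$, and $Z_2$ that of $h\in\Gamma(\cE^*)$. They are disjoint. Their closures both contain $o$, since $Z_1$ contains the curve $\langle x\rangle=\langle v\rangle$ and $Z_2$ contains the curve $x^\perp=\ker h$. Their components have dimensions at least $e$ and $q$, respectively. As the closures meet only at $o$, the dimensions are exactly $e$ and $q$. Let $\mu$ be the intersection multiplicity of the cycles $[\overline Z_1]$ and $[\overline Z_2]$ at $o$. We compute it with the refined Gysin map $\delta^!$ of the diagonal $\delta:S\to S\times S$, as in \cite[Chapters 6 and 14]{Ful}.

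Let $T$ be the closure of the graph of $(\langle x\rangle,\cE):S\setminus o\to\mathbb P^{b-1}\times\mathrm{Gr}(e,b)$. All our bundles extend to $T$. The fiber $D$ over $o$ is a proper Cartier divisor. The class $\eta=c_1(\cO_T(-D))$ is the pull-back of the hyperplane class, and $\deg(\eta^{b-1}\cap[D])=1$. With $\cF=x^\perp/\cE$, we have
\begin{equation}\label{chern}
c_q(\cQ)=\eta\,c_{q-1}(\cF),\qquad
c_{q-1}(\cF)\,c_e(\cE^*)=(-1)^r\eta\,c_{b-2}(\cN_0)=(-1)^r\eta^{b-1}.
\end{equation}
The fiber product $T\times_ST$ is the union of the diagonal $\Delta_T$ and $D\times D$. Hence $\delta^![T\times T]=[\Delta_T]+\gamma$ for some $b$-cycle $\gamma$ on $D\times D$.

The localized top Chern classes of $v$ and $h$ on $T$ push forward to $[\overline Z_1]$ and $[\overline Z_2]$. Moreover $v$ and $h$ have no common zero on $T$, so $\Delta_T$ contributes nothing to the intersection. Therefore
$$\mu=\deg\bigl((c_q(\cQ)\times c_e(\cE^*))\cap\gamma\bigr).$$
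On the other hand, intersecting $\delta^![T\times T]$ with the divisor $D\times T$ gives
$$[\Delta_D]-(\eta\times1)\cap\gamma=\delta^![D\times T]=[D]\times z$$
on $D\times D$, where $z$ is a zero-cycle on $D$. Cap this with $c_{q-1}(\cF)\times c_e(\cE^*)$. The right side becomes zero, and \eqref{chern} gives $\mu=(-1)^r$.

But $\mu$ is at least the product of the multiplicities of the two cycles at $o$ \cite[Corollary 12.4]{Ful}. Thus $[\overline Z_1]$ has multiplicity one, so near $o$ it is a smooth variety $Z$ of dimension $e$. The scheme $Z_1$ is a generically reduced local complete intersection, so it equals $Z\setminus o$.

\smallskip
{\it Step 2; $w$ has a nonzero linear part.} On $Z\setminus o$ the bundle $\cQ$ is the normal bundle, hence trivial. Since $e\geq2$, the surjection $\cO^b/\langle v\rangle\to\cQ$ on $Z\setminus o$ is given by a $q\times(b-1)$ matrix over $\cO_{Z,o}$. Its ideal $I$ of maximal minors is generated by the coordinates of $w|_Z$. So $I$ has grade $e=(b-1)-q+1$, and the Buchsbaum--Rim complex of the matrix is exact \cite[Theorem A2.10]{Eis}. In particular, every vector in the kernel has its entries in $I$.

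One such vector is $x$ modulo $v$. Its entries are $b-1$ members of a regular system of parameters of $S$. As $\dim Z\ge2$, one of them vanishes only to first order on $Z$. Hence the linear part $w_1(x)$ of $w$ is nonzero.

\smallskip
{\it Step 3; the contradiction.} For general $x$, the vector $w_1(x)$ defines an $e$-plane $E_x$ with $x\in E_x\subset x^\perp$. These planes lie in a linear subspace of the Grassmannian. So they all contain a fixed $(e-1)$-plane, or they all lie in a fixed $(e+1)$-plane. In the first case $E_x\subset x^\perp$ gives $e=1$. In the second, $x\in E_x$ gives $e+1=b$. Both are excluded.

\smallskip
(b) An endomorphism of $\cN_0$ gives a map $\Omega^1(1)=x^\perp\to\cO^b/\langle x\rangle=T_{\mathbb P}(-1)$ on $\mathbb P^{b-1}$. By the Euler sequence, $H^1(T_{\mathbb P}(-2))=0$ and $H^0(T_{\mathbb P}(-1))=k^b$, so this map is induced by a constant matrix. The matrix preserves every line, hence is scalar. Thus $\End(\cN_0)=k$, and consequently $\Hom(\cN_0,\cN_0(j))=0$ for $j<0$. It follows that
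$$\End(\cN)=k\times\prod_{j\geq1}\Hom(\cN_0,\cN_0(j)).$$
If $\psi^n$ has no term of degree $0$, neither has $\psi$. Then $\psi^n$ has no term of degree $1$.
\end{proof}

\subsection{Preliminary; admissible modules}\label{adm}
From now on $\Delta$ is strongly irreducible of degree $b$, and $p\nmid\Delta(0)$. A {\it lattice} is a finitely generated $\Z[t^{\pm1}]$-module $L$ which has no $\Z$-torsion and is annihilated by a power of $\Delta$. Then $L\otimes\Z_{(p)}$ is free of some finite rank $d$, and $1-t$ is invertible on $L$.

Let $k$ be $\Z_p$ or $\F_p$. Let $(R,\m)$ be the localization of $k[L]$ at the kernel of the augmentation $k[L]\to\F_p$. There is a subgroup $\Z^d\subset L$ whose quotient is torsion of order prime to $p$. So $R$ is a union of local \'etale extensions of the corresponding ring for $\Z^d$. It is therefore a regular Noetherian local ring, with completion $\wh R\cong k[[x_1,\dots,x_d]]$. Let $F$ be the fraction field of $R$. Fix $N\geq1$, and form the skew Laurent rings
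$$\Lambda=R[s^{\pm1}]\subset\Lambda_F=F[s^{\pm1}],\qquad s[a]s^{-1}=[t^Na].$$
They are localizations of the group ring of $L\rtimes N\Z$. We use the involution $g\mapsto g^{-1}$ to convert right modules to left modules. The ring $\Lambda_F$ is a principal ideal domain, and $H^\vee:=\Ext^1_{\Lambda_F}(H,\Lambda_F)$ is an exact duality on its modules of finite $F$-dimension.

The Rees ring $(\bigoplus_n\m^n)[s^{\pm1}]$ is Noetherian, so $\m\Lambda$ has the Artin--Rees property. Hence $\m$-adic completion $X\mapsto\wh X=\wh\Lambda\otimes_\Lambda X$ is exact on finitely generated $\Lambda$-modules. We call such a module {\it admissible} if $X/\m X$ is finite, or equivalently if $\wh X$ is finitely generated over $\wh R$. Submodules, quotients and extensions of admissible modules are admissible. We put
$$\rk X:=\mathrm{rank}_{\wh R}\wh X,\qquad X_F:=F\otimes_RX .$$
Since $\Lambda$ is not admissible, $X$ has no free submodule, and $X_F$ has finite dimension over $F$. This dimension may be larger than $\rk X$.

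Part (i) of the next lemma follows arguments of Bergman \cite{Ber} and Roseblade \cite{Ros} for group rings.

\begin{lem}\label{alg}
Let $X$ be admissible.
\begin{enumerate}
\item[\rm(i)] If $X$ is $R$-torsion, then $\rk X=0$. If moreover $k=\F_p$ and $d=b$, then $X$ is finite.
\item[\rm(ii)] The module $\Ext^j_\Lambda(X,\Lambda)$ is admissible, with completion $\Ext^{j-1}_{\wh R}(\wh X,\wh R)$.
\item[\rm(iii)] The number $\rk X$ depends only on the $\Lambda_F$-module $X_F$. It defines an additive function on the subquotients of such modules, which is unchanged by $H\mapsto H^\vee$.
\item[\rm(iv)] If $k=\F_p$ and $d=b$, then $\wh X$ is locally free on the punctured spectrum of $\wh R$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\p\neq0$ be a prime of $R$ which is the annihilator of some $\xi\in X$. Suppose that the primes $s^n\p s^{-n}$ are all distinct. They have equal height, so the sum $\Lambda\xi=\sum_ns^nR\xi$ is direct. Then $\Lambda\xi$ is not admissible, which is absurd. Thus the orbit of $\p$ is finite, and its intersection is a nonzero invariant ideal. The elements killed by this ideal form a nonzero $\Lambda$-submodule. By Noetherian induction, $X$ is killed by a finite product of such ideals. In particular $\rk X=0$.

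For the second claim it suffices to show $\p=\m$. The residue field of $\p$ has transcendence degree $n<b$ over $\F_p$. By \cite{BG}, the restrictions to $L$ of its real valuations form a finite union of rational polyhedral cones in $\Hom(L,\mathbb R)$, of dimension $n$. (One may replace $L$ by $\Z^b$ here, as $\F_p[L]$ is integral over $\F_p[\Z^b]$.) A power of $t$ preserves this set, so a further power preserves the span of an $n$-dimensional cone. Strong irreducibility gives $n=0$, and $\p$ is maximal.

(ii) Put $\Lambda_1=\wh R[s^{\pm1}]$. The ring $\wh\Lambda$ is the completion of both $\Lambda$ and $\Lambda_1$, and is flat over both. Also $\wh X=\wh\Lambda\otimes_{\Lambda_1}\wh X$. Hence $\Ext^j_\Lambda(X,\Lambda)$ and $\Ext^j_{\Lambda_1}(\wh X,\Lambda_1)$ have the same completion. Now use the exact sequence
$$0\to\Lambda_1\otimes_{\wh R}\wh X\xrightarrow{\ 1-s^{-1}\otimes s\ }\Lambda_1\otimes_{\wh R}\wh X\to\wh X\to0 .$$
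On $\Ext^j_{\wh R}(\wh X,\wh R)[s^{\pm1}]$ it induces the identity minus a bijection which shifts the $s$-degree by one. This map is injective, with cokernel $\Ext^j_{\wh R}(\wh X,\wh R)$. The claim follows.

(iii) Suppose $X_F=X'_F$. By (i), we may replace $X$ and $X'$ by their images in this module, and then both by their intersection. Every subquotient of $X_F$ comes from a subquotient of $X$. The claim on duals is (ii) with $j=1$.

(iv) For $j\geq2$ the module $\Ext^j_\Lambda(X,\Lambda)$ is $R$-torsion, since $\Lambda_F$ is a principal ideal domain. By (i) and (ii), $\Ext^i_{\wh R}(\wh X,\wh R)$ is finite for all $i\geq1$. As $\wh R$ is regular, this proves (iv).
\end{proof}

Admissible modules arise as follows. Let $Z$ be a connected space of the homotopy type of a finite complex, with a homomorphism $\pi_1(Z)\to L\rtimes\Z$ which maps onto $\Z$. Let $\pi_1(Z_N)\to P$ be a homomorphism to a finite $p$-group, and $\sigma$ a finitely generated right $k[P]$-module. The diagonal right action makes $\sigma\otimes_k\Lambda$ a local system of left $\Lambda$-modules on $Z_N$.

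\begin{lem}\label{hom}
Assume that $H_*(Z_\infty;\F_p)$ is finite. Then $H_j(Z_N;\sigma\otimes\Lambda)$ is admissible, with completion $\varprojlim_nH_j(Z_\infty;\sigma\otimes R/\m^n)$. If $\sigma$ is $k$-free, these completions are the homology of a minimal free $\wh R$-complex with ranks $\dim H_j(Z_\infty;\sigma/p\sigma)$.
\end{lem}
\begin{proof}
Let $C$ be the twisted cellular complex. By Shapiro's lemma, $C/\m^nC=C_*(Z_\infty;\sigma\otimes R/\m^n)$. Its homology is finite, because the coefficients have a finite filtration with trivial quotients $\F_p$. This gives the formula for the completion.

Let $\sigma$ be $k$-free. Write $C/\m C$ as the sum of its homology and a contractible complex with basis $\{e_\alpha,\partial e_\alpha\}$. Lifts of the $e_\alpha$ and their boundaries topologically span a contractible subcomplex of $\wh C$, and the quotient is the required minimal complex. This proves admissibility for $k$-free $\sigma$. Any other $\sigma$ is a quotient of a $k$-free module by a $k$-free submodule.
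\end{proof}

\subsection{The second order modules of one $3$-manifold}\label{single}
Let $Y$ have polynomial $\Delta$, and let $L$ be a lattice with $A\subset L\subset A\otimes\Q$. The quotient $L/A$ is finite; let $(L/A)_p$ be its $p$-primary part. Let $P$ be a finite $p$-group which is the quotient of $\pi'$ by a normal subgroup of $\pi$. Choose $N$ such that $t^N$ acts trivially on $P$ and on $L/A$. We then have a homomorphism
$$\pi_1(Y_N)=\pi'\rtimes\langle t^N\rangle\longrightarrow P\times(L\rtimes N\Z),\qquad t^N\mapsto(1,s).$$
Take $k=\Z_p$. For a finitely generated $\Z_p[P]$-module $\sigma$, define
$$B(\sigma):=H_1(Y_N;\sigma\otimes\Lambda),$$
and write $\wh H_j(\sigma)$ for the completion of $H_j(Y_N;\sigma\otimes\Lambda)$.

Let $\wh X_{(p)}$ denote the localization of $\wh X$ at the prime $p\wh R$. Let $\cC$ be the quotient of the category of admissible modules by the Serre subcategory of those with $\wh X_{(p)}=0$. Then $X\mapsto\wh X_{(p)}$ is an exact faithful functor from $\cC$ to finitely generated modules over a discrete valuation ring. The category $\cC$ depends only on $L$, $N$ and $p$.

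Put $\bar R=\wh R/p\wh R$, and let $U$ be its punctured spectrum. By Lemma \ref{alg}(iv), an admissible module $X$ killed by $p$ gives a vector bundle $\wh X|_U$. This is an exact faithful functor on the corresponding full subcategory of $\cC$. In particular, it takes subobjects to subbundles.

\begin{lem}\label{basic}
{\rm(i)} If $(L/A)_p=0$, then $\wh H_1(\F_p)|_U\cong\cN$ in suitable coordinates.

{\rm(ii)} The functor $B$ is exact as a functor to $\cC$. If $\sigma$ is $\Z_p$-free, then $\wh H_1(\sigma)$ is a torsion-free $\wh R$-module.

{\rm(iii)} If $p\sigma=0$, there is a natural $\bar R$-isomorphism
$$H^1(U,\wh H_1(\sigma))\cong\wh H_0(\sigma)=(\sigma\otimes\bar R)_{\pi'} .$$
For $\sigma=\F_p$ this module is $\F_p[(L/A)_p]$.
\end{lem}
\begin{proof}
(i) The minimal complex for $\F_p$ has the form
$$\bar R\xrightarrow{\ x\ }\bar R^{\,b}\xrightarrow{\ y\ }\bar R .$$
Its $H_0$ is $\F_p$, so the entries of $y$ are a regular system of parameters. The same holds for $x$. Otherwise some surjection $\bar R\to\F_p[\epsilon]/(\epsilon^2)$ kills $x$. It corresponds to a nonzero class $u\in H^1(Y_\infty;\F_p)$ whose connecting map $u\cap\cdot:H_2(Y_\infty;\F_p)\to H_1(Y_\infty;\F_p)$ vanishes, contrary to Milnor duality.

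By exactness of the Koszul complex, $x=Jy^{T}$ for an alternating matrix $J$, which must be invertible. Thus $y=\omega(x,\cdot)$ for a unimodular alternating form $\omega$ over $\bar R$. Choose a symplectic basis, and take the entries of $x$ in this basis as coordinates.

(ii) For general $L$, the minimal complex for $\F_p$ is obtained from the one for $L=A$ by a finite flat base change. Hence $\wh H_j(\F_p)=0$ for $j\geq2$, the module $\wh H_0(\F_p)$ is finite, and $\wh H_1(\F_p)$ is torsion-free over $\bar R$. By induction on the length, the first two statements hold for all finite $\sigma$, and the third holds if $p\sigma=0$.

Let $\sigma$ be $\Z_p$-free. Then $\wh H_j(\sigma)/p$ embeds in $\wh H_j(\sigma/p)$. So $\wh H_j(\sigma)=0$ for $j\ge2$, and $\wh H_0(\sigma)_{(p)}=0$. These two statements therefore hold for all $\sigma$, which proves exactness. For free $\sigma$ we also see that $\wh H_1(\sigma)$ has no $p$-torsion, and that its reduction modulo $p$ is torsion-free over $\bar R$. By Krull's intersection theorem it is torsion-free.

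(iii) The minimal complex $C_2\to C_1\to C_0$ of free $\bar R$-modules is exact on $U$ except in degree one. Since $b\ge4$, we have $H^0(U,\cO)=\bar R$ and $H^1(U,\cO)=H^2(U,\cO)=0$. Hence $H^1(U,\wh H_1)=H^1(U,\ker\partial_1)=\mathrm{coker}\,\partial_1$.
\end{proof}

\begin{prop}\label{simple}
The object $B(\F_p)$ of $\cC$ is simple, and its endomorphism ring is $\F_p$.
\end{prop}
\begin{proof}
If the object is simple, its endomorphism ring is a division ring. This ring acts $\bar R$-linearly on the nonzero cyclic module in Lemma \ref{basic}(iii). So it maps to $\F_p$, and equals $\F_p$. If $(L/A)_p=0$, simplicity follows from Lemma \ref{basic}(i) and Proposition \ref{null}(a).

In general, let $L^\flat/A$ be the prime-to-$p$ part of $L/A$. Let $B^\flat\in\cC^\flat$ be the object $B(\F_p)$ formed with the lattice $L^\flat$. After restriction of scalars,
$$B(\F_p)=\bigoplus_{a\in L/L^\flat}[a]B^\flat .$$
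Each summand is stable under $s$, by the choice of $N$. Each has underlying bundle $\cN$, so it is simple in $\cC^\flat$. We claim that the summands are pairwise non-isomorphic. Granting this, a nonzero subobject of $B(\F_p)$ is a sum of some of them. It is stable under $L$, so it is the sum of all.

The classes $a$ with $[a]B^\flat\cong B^\flat$ form a subgroup of the $p$-group $L/L^\flat$. If the claim fails, there is such an $a$ of order $p$. On bundles, write the isomorphism $B^\flat\to[a]B^\flat$ as $[a]\psi$, with $\psi\in\End(\cN)$. Its $p$-fold iterate $[pa]\psi^p$ is an automorphism of $B^\flat$ in $\cC^\flat$, hence a scalar $c\in\F_p^\times$. Therefore
$$(\psi-c)^p=c\,([-pa]-1).$$
Since $pa\notin pL^\flat$, the right side vanishes to order exactly one. This contradicts Proposition \ref{null}(b).
\end{proof}

\begin{prop}\label{full}
The functor $B$ is fully faithful on finite $\Z_p[P]$-modules. If $\sigma$ is finite or $\Z_p$-free, every subobject of $B(\sigma)$ in $\cC$ equals $B(\tau)$ for a submodule $\tau\subset\sigma$.
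\end{prop}
\begin{proof}
First let $\sigma$ be a non-split extension of $\F_p$ by $\F_p$. We check that $B(\sigma)\not\cong B(\F_p)^2$. If $p\sigma\neq0$, then $p$ is nonzero on $B(\sigma)$ by exactness. If $p\sigma=0$, then $\sigma$ is a cyclic $\F_p[A]$-module. So $\wh H_0(\sigma)$ is cyclic over $\bar R$, whereas $\wh H_0(\F_p)^2$ is not. Now apply Lemma \ref{basic}(iii).

Thus $B$ is bijective on $\Hom(\F_p,\F_p)$ and injective on $\Ext^1(\F_p,\F_p)$. The only simple module is $\F_p$. By the five lemma and induction on lengths, $B$ is bijective on $\Hom$ and injective on $\Ext^1$ for all finite modules. For finite $\sigma$, a simple subobject of $B(\sigma)$ is the image of a map from $B(\F_p)$, so it comes from a submodule. Induction gives the same for all subobjects.

Finally, let $\sigma$ be free and $X\subset B(\sigma)$. The image of $X$ in $B(\sigma/p^n)$ is $B(\tau_n)$, where the $\tau_n$ form a surjective inverse system. Put $\tau=\varprojlim\tau_n\subset\sigma$. Then $X$ and $B(\tau)$ have the same image in every $B(\sigma/p^n)$. They are equal by Krull's theorem over $\wh R_{(p)}$.
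\end{proof}

Let $\varrho$ be an irreducible $\Q_p[P]$-module. By an {\it integral form} of $\varrho$ we mean a nonzero finitely generated $\Z_p[P]$-submodule $\sigma$. The module $B(\sigma)_F=H_1(Y_N;\varrho\otimes\Lambda_F)$ depends only on $\varrho$.

\begin{lem}\label{factor}
{\rm(i)} Counted with multiplicity, $B(\sigma)_F$ has exactly one composition factor $\cS(\varrho)$ of positive rank. It satisfies $\cS(\varrho)^\vee\cong\cS(\varrho)$.

{\rm(ii)} Take two sets of data $(Y_i,P_i,\varrho_i)$, $i=0,1$, with the same $L$ and $N$. If $\cS_0(\varrho_0)\cong\cS_1(\varrho_1)$, then $B_0(\tau_0)\cong B_1(\tau_1)$ in $\cC$ for some integral forms $\tau_i$ of $\varrho_i$.

{\rm(iii)} For fixed $Y$ and $P$, the module $\cS(\varrho)$ determines $\varrho$.
\end{lem}
\begin{proof}
(i) The rank of $B(\sigma)$ is positive by exactness. By Proposition \ref{full}, each submodule has rank zero or full rank. This gives the first claim. Characters of $\Q_p$-representations of $p$-groups are rational, so $\varrho$ is self-dual. Poincar\'e duality then gives $B(\sigma)_F^\vee\cong B(\sigma)_F$. Since duality preserves rank, it preserves $\cS(\varrho)$.

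(ii) Take integral forms $\sigma_i$. As in the proof of Lemma \ref{alg}(iii), the modules $B_0(\sigma_0)$ and $B_1(\sigma_1)$ have a common subquotient $X$ of positive rank. Submodules of $B_i(\sigma_i)$ of rank zero vanish in $\cC$, by Lemma \ref{basic}(ii). So $X$ is a nonzero subobject of both in $\cC$, and Proposition \ref{full} applies.

(iii) By (ii) and full faithfulness, $\tau_0/p^n\cong\tau_1/p^n$ for all $n$. Hence the two characters agree.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{cob}
Put $\Gamma=\pi_1(W)=\Gamma'\rtimes\langle t_0\rangle$, and use a path in $W$ to map $\pi_1(Y_1)$ to $\Gamma$. By the Wang sequence, $t-1$ is surjective on the finitely generated $\F_p[t^{\pm1}]$-modules $H_*(W_\infty,(Y_0)_\infty;\F_p)$. Hence $H_*(W_\infty;\F_p)$ is finite, and the pro-$p$ completion $V$ of $\Gamma'$ is finitely generated.

Let $L'$ be the image of $H_1(W_\infty;\Z)$ in the $\Delta$-primary summand of $H_1(W_\infty;\Q)$, and put $L=L'\cap\mathbf A$. Both are lattices, $L$ contains $A_0$ and $A_1$, and $L'/L$ is torsion-free. We write $R',F',\Lambda'$ for the rings of \S\ref{adm} formed with $L'$.

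Let $P$ be the quotient of $V$ by a characteristic open subgroup, and let $P_i\subset P$ be the image of $\pi_1(Y_i)'$. Choose $N$ such that $t^N$ acts trivially on $L/A_0$ and $L/A_1$, and such that $t_0^N$ and $t_1^N$ have the same central image in $P\rtimes\Z$. This gives a homomorphism
$$\pi_1(W_N)\longrightarrow P\times(L'\rtimes N\Z).$$
On $(Y_i)_N$ it restricts to the homomorphism of \S\ref{single} for $P_i$ and $L$, up to conjugation by an element of $L'$. Here we use that $1-t$ is invertible on $L'$. So we obtain two functors $B_0,B_1$ with values in one category $\cC$.

There need not be an equivariant retraction of $L'\otimes\Q$ onto $\mathbf A$. The next lemma takes its place.

\begin{lem}\label{descent}
Let $H$ be a $\Lambda_F$-module of finite $F$-dimension. Every $s$-invariant $F'$-subspace of $F'\otimes_FH$ is defined over $F$.
\end{lem}
\begin{proof}
The ring $F\otimes_{k[L]}k[L']$ is graded by $L'/L$. It is a directed union of Laurent polynomial rings over $F$, each free over the smaller ones. Choose a Pl\"ucker vector $w$ of the subspace whose coordinates lie in one of these rings and have no common factor. They have no common factor in the larger rings either. Then $sw$ is another such vector, so it is $w$ times a unit, and units are homogeneous.

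Hence $t^N$ carries the finite support of $w$ in $L'/L$ to a translate of itself. Differences of elements of the support are therefore periodic under $t$. No eigenvalue of $t$ is a root of unity, so the support is a single point.
\end{proof}

For $k=\Z_p$ or $\F_p$, put $H_{(i)}=H_1((Y_i)_N;k[P]\otimes\Lambda_F)$. By Lemma \ref{descent}, the kernel of
$$F'\otimes_F(H_{(0)}\oplus H_{(1)})\longrightarrow H_1(W_N;k[P]\otimes\Lambda'_{F'})$$
equals $F'\otimes\cL$ for a submodule $\cL\subset H_{(0)}\oplus H_{(1)}$. We write $[H:\cS]$ for the multiplicity of a simple module $\cS$ in $H$.

\begin{lem}\label{FM}
Let $\cS$ be a simple $\Lambda_F$-module with $\cS^\vee\cong\cS$. Then $[H_{(0)}:\cS]+[H_{(1)}:\cS]$ is even, and $2\,[\cL\cap H_{(0)}:\cS]\leq[H_{(0)}:\cS]$.
\end{lem}
\begin{proof}
We argue as in \cite[Theorem 4.4]{COT}. By Lemma \ref{hom}, the homology of $W_N$ and of $\partial W_N$ with coefficients in $k[P]\otimes\Lambda'_{F'}$ has finite $F'$-dimension. Poincar\'e duality and universal coefficients therefore identify the map $H_2(W_N,\partial W_N)\to H_1(\partial W_N)$ with the dual of $H_1(\partial W_N)\to H_1(W_N)$. So $\cL$ is its own annihilator under the duality on $H=H_{(0)}\oplus H_{(1)}$, and this duality respects the two summands. Thus $\cL\cong(H/\cL)^\vee$, which gives the first claim. Also $\cL\cap H_{(0)}$ embeds in $(H_{(0)}/(\cL\cap H_{(0)}))^\vee$, which gives the second.
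\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $p$ be any prime not dividing $\Delta(0)$. Take $k=\F_p$ and $P$ trivial. By Proposition \ref{simple}, each $H_{(i)}$ has exactly one composition factor of positive rank. This factor is self-dual, since $H_{(i)}$ is. By Lemma \ref{FM}, the two factors are isomorphic. So $B_0(\F_p)$ and $B_1(\F_p)$ have a common subquotient of positive rank over $\bar R$. Being simple, they are isomorphic in $\cC$.

Lemma \ref{basic}(iii) now gives an isomorphism of $\bar R$-modules
$$\F_p[(L/A_0)_p]\cong\F_p[(L/A_1)_p].$$
The same elements of $L$ act trivially on both sides. Therefore $A_0\otimes\Z_{(p)}=A_1\otimes\Z_{(p)}$ in $\mathbf A$. Letting $p$ vary proves the first claim. The Blanchfield pairing takes values in the $\Delta$-torsion of $\Q(t)/\Z[t^{\pm1}]$. This embeds in $\Q(t)/\Q[t^{\pm1}]$ because $\Delta$ is primitive, and the same holds after inverting $\Delta(0)$. So $\iota$ restricts to an isometry.
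\end{proof}

\subsection{Proofs of Theorem \ref{thmB} and Corollary \ref{corB}}\label{last}
We now take $k=\Z_p$, and write $\Sigma_i=\Sigma_p(Y_i)$.

\begin{lem}\label{inj}
The homomorphisms $\Sigma_i\to V$ are injective.
\end{lem}
\begin{proof}
By symmetry we may take $i=0$. Let $J$ be the kernel and $I$ the image, and suppose $J\neq1$. We use continuous homology of pro-$p$ groups. First homology with coefficients in a finite $p$-group, on which the action is through a $p$-group, is unchanged by pro-$p$ completion. So Lemma \ref{hom} identifies the completion of $B_0(\sigma)$ with $H_1(\Sigma_0;\sigma\otimes\wh R)$. The corresponding statement holds for $W$, $V$ and $\wh R'$.

The group $J$ acts trivially on $\wh R$, since $A_0\otimes\Z_p$ embeds in the quotient $L'\otimes\Z_p$ of $V$. Hence the diagonal module $\Z_p[[I]]\,\wh\otimes\,\wh R$ is induced from the trivial $J$-module $\wh R$. With these coefficients, $H_1(\Sigma_0)=J^{\rm ab}\,\wh\otimes\,\wh R\neq0$, while $H_1(I)=0$. Continuous homology commutes with inverse limits. So, for some $P$, the map
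\begin{equation}\label{toI}
H_1(\Sigma_0;\sigma\otimes\wh R)\longrightarrow H_1(I;\sigma\otimes\wh R)
\end{equation}
has a nonzero kernel when $\sigma=\Z_p[P_0]$. By Lemma \ref{basic}(ii), this kernel has positive rank. Inverting $p$ and decomposing, we find an integral form $\sigma$ of an irreducible $\Q_p[P_0]$-module $\varrho$ for which the kernel of \eqref{toI} has positive rank.

Take any $P_0$-embedding $\sigma\to\Z_p[P]$, and consider the induced map
$$R'\otimes_RB_0(\sigma)\longrightarrow H_1(W_N;\Z_p[P]\otimes\Lambda').$$
Its completion kills the kernel of \eqref{toI}. Since completion is exact, its own kernel has positive rank. Extension from $R$ to $R'$ preserves ranks. Thus $\cL\cap B_0(\sigma)_F$ has positive rank, and so it has $\cS_0(\varrho)$ as a composition factor.

This applies to each copy of $\varrho$ in a decomposition of $\Q_p[P]$ over $P_0$. By Lemma \ref{factor}(iii), we get $[\cL\cap H_{(0)}:\cS_0(\varrho)]=[H_{(0)}:\cS_0(\varrho)]>0$. This contradicts Lemma \ref{FM}.
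\end{proof}

We need two facts about the group ring of a finite $p$-group $P$.
\begin{itemize}
\item (Roggenkamp--Scott \cite{RS}.) A subgroup of order $|P|$ in the group of units of augmentation one of $\Z_p[P]$ is conjugate to $P$ by a unit.
\item (Coleman \cite{Col}.) If a unit $u$ of $\Z_p[P]$ normalizes $P$, it induces an inner automorphism $\alpha$ of $P$. Indeed, the coefficients of $u$ are constant on the orbits of the action $x\mapsto\alpha(g)xg^{-1}$. Their sum is prime to $p$, so this action has a fixed point.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $P$ and $N$ as in \S\ref{cob}.

\smallskip
{\it Step 1; $B_0$ and $B_1$ have the same image.} Let $\varrho_0$ be an irreducible $\Q_p[P_0]$-module. Its multiplicity in $\Q_p[P]$ is $[P:P_0]$ times a divisor of a character degree of $P_0$. This is a power of $p$, hence odd. By Lemma \ref{factor}, it equals $[H_{(0)}:\cS_0(\varrho_0)]$. Lemma \ref{FM} shows that $\cS_0(\varrho_0)$ occurs in $H_{(1)}$, so it is some $\cS_1(\varrho_1)$. By Lemma \ref{factor}(ii), there are integral forms $\tau_i$ with
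$$B_0(\tau_0/p^n)\cong B_1(\tau_1/p^n)\quad\text{for all }n .$$
Every finite $\Z_p[P_0]$-module is a subquotient of a direct sum of such modules $\tau_0/p^n$. By Proposition \ref{full} and symmetry, $B_0$ and $B_1$ identify the finite modules over $\Z_p[P_0]$ and over $\Z_p[P_1]$ with the same full subcategory of $\cC$. Let $\Theta=B_1^{-1}B_0$ be the resulting equivalence.

\smallskip
{\it Step 2; an isomorphism of groups.} The two group rings are local. So $\Theta$ takes $\Z/p^n[P_0]$, the unique indecomposable projective among the modules killed by $p^n$, to $\Z/p^n[P_1]$. Choosing compatible generators, we see that $\Theta$ is induced by a $\Z_p$-algebra isomorphism $\theta:\Z_p[P_0]\to\Z_p[P_1]$. This $\theta$ is unique up to inner automorphisms. It preserves augmentations, because $\Z_p$ contains no nontrivial root of unity of $p$-power order. By the theorem of Roggenkamp and Scott, we may assume $\theta(P_0)=P_1$.

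Conjugation by $t$ is an automorphism of $\Lambda$, and induces a self-equivalence of $\cC$. Let $\varphi_i$ denote conjugation by $t_i$ on $P_i$. The deck transformation of $(Y_i)_N$ shows that $B_i$ carries twisting by $\varphi_i$ to this self-equivalence. Hence $\theta\varphi_0$ and $\varphi_1\theta$ induce isomorphic functors, and differ by an inner automorphism of $\Z_p[P_1]$. By Coleman's lemma, they differ by an inner automorphism of $P_1$.

\smallskip
{\it Step 3; the abelianization.} By Theorem \ref{thmA}, we identify $A_0/p^n$ with $A_1/p^n$, and call this group $A/p^n$. Suppose that it is a quotient of both $P_0$ and $P_1$, so that $\theta$ induces an automorphism $\bar\theta$ of it. On $\sigma=\F_p[A/p^n]$, the functor $\Theta$ carries multiplication by $a$ to multiplication by $\bar\theta(a)$. Under the natural isomorphism of Lemma \ref{basic}(iii), these become multiplication by $[-a]$ and by $[-\bar\theta(a)]$ on the $\bar R$-module $\F_p[(L/p^nA_0)_p]$. They are intertwined by an $\bar R$-linear isomorphism, so they are equal. Thus $\bar\theta$ is the identity.

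\smallskip
{\it Step 4; passage to the limit.} Let $\Sigma_i^{(n)}$ be the finite quotient of $\Sigma_i$ by the $n$-th term of its lower $p$-central series. By Lemma \ref{inj}, for large $P$ it is also the corresponding quotient of $P_i$. Hence there is a pair $(\theta_n,g_n)$, where $\theta_n:\Sigma_0^{(n)}\to\Sigma_1^{(n)}$ is an isomorphism inducing $\iota$ on abelianizations, $g_n\in\Sigma_1^{(n)}$, and
$$\theta_n(t_0xt_0^{-1})=g_nt_1\,\theta_n(x)\,(g_nt_1)^{-1}\quad\text{for all }x.$$
These pairs form an inverse system of non-empty finite sets. An element $(\theta,g)$ of the limit gives the required isomorphism, by $x\mapsto\theta(x)$ and $t_0\mapsto gt_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
A homomorphism $\pi_1(Y)\to G$ over $\Z$ extends uniquely and continuously to $\Pi_p(Y)$. So Theorem \ref{thmB} gives the bijection.

The map $H^j(\Sigma_p(Y);\F_p)\to H^j(Y_\infty;\F_p)$ is bijective for $j\leq1$ and injective for $j=2$. By Milnor duality it is also surjective for $j=2$, and $\Sigma_p(Y)$ is an infinite Demushkin group. Such a group has cohomological dimension two \cite[I.4.5]{Ser}. Hence the map is bijective in all degrees. By induction on the order of $M$, the same holds with coefficients in $M$.

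Define $H^*(\Pi_p(Y);M)$ as the direct limit of $H^*(P\rtimes\Z;M)$ over the $t$-invariant finite quotients $P$ of $\Sigma_p(Y)$. Comparing Wang sequences gives $H^*(\Pi_p(Y);M)\cong H^*(Y;M)$, naturally in $M$ and compatibly with products. This yields the isomorphisms of the corollary.

It remains to check the evaluations. Let $\nu_i\in H_2((Y_i)_\infty;\Z)$ be the Wang boundary of $[Y_i]$; it is a lift of the capped Seifert surface. The classes $\nu_0$ and $\nu_1$ agree in $H_2(W_\infty;\Z)$, since $[Y_0]$ and $[Y_1]$ agree in $H_3(W;\Z)$. So their images in $\bigwedge^2\mathbf A$ agree. Now $H^2((Y_i)_\infty;\Z/p^n)$ is generated by products of classes of degree one, and our isomorphism induces $\iota$ in degree one. Therefore it preserves evaluation on $\nu_i$. Finally, the Wang isomorphism $H^2((Y_i)_\infty;\Z/p^n)\cong H^3(Y_i;\Z/p^n)$ shows that it preserves evaluation on $[Y_i]$.
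\end{proof}

\begin{thebibliography}{COT}
\small
\bibitem[Art]{Art} M. Artin, {\it Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem[Ber]{Ber} G. M. Bergman, {\it The logarithmic limit-set of an algebraic variety}, Trans. Amer. Math. Soc. 157 (1971).
\bibitem[BG]{BG} R. Bieri, J. R. J. Groves, {\it The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. 347 (1984).
\bibitem[Bla]{Bla} R. C. Blanchfield, {\it Intersection theory of manifolds with operators with applications to knot theory}, Ann. of Math. 65 (1957).
\bibitem[CG1]{CG1} A. J. Casson, C. McA. Gordon, {\it Cobordism of classical knots}, in \`A la recherche de la topologie perdue, Birkh\"auser, 1986.
\bibitem[CG2]{CG2} A. J. Casson, C. McA. Gordon, {\it A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. 74 (1983).
\bibitem[COT]{COT} T. D. Cochran, K. E. Orr, P. Teichner, {\it Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).
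\bibitem[Col]{Col} D. B. Coleman, {\it On the modular group ring of a $p$-group}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem[Cro]{Cro} R. H. Crowell, {\it The group $G'/G''$ of a knot group $G$}, Duke Math. J. 30 (1963).
\bibitem[Eis]{Eis} D. Eisenbud, {\it Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem[Ful]{Ful} W. Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GR]{GR} S. Garoufalidis, L. Rozansky, {\it The loop expansion of the Kontsevich integral, the null-move and $S$-equivalence}, Topology 43 (2004).
\bibitem[Gil]{Gil} P. M. Gilmer, {\it Ribbon concordance and a partial order on $S$-equivalence classes}, Topology Appl. 18 (1984).
\bibitem[GHS]{GHS} H. Glover, W. Homer, R. Stong, {\it Splitting the tangent bundle of projective space}, Indiana Univ. Math. J. 31 (1982).
\bibitem[Gor]{Gor} C. McA. Gordon, {\it Ribbon concordance of knots in the $3$-sphere}, Math. Ann. 257 (1981).
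\bibitem[KL]{KL} P. Kirk, C. Livingston, {\it Twisted Alexander invariants, Reidemeister torsion, and Casson--Gordon invariants}, Topology 38 (1999).
\bibitem[Lev]{Lev} J. Levine, {\it Knot cobordism groups in codimension two}, Comment. Math. Helv. 44 (1969).
\bibitem[Liv]{Liv} C. Livingston, {\it Seifert forms and concordance}, Geom. Topol. 6 (2002).
\bibitem[Mil]{Mil} J. Milnor, {\it Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.
\bibitem[Miy]{Miy} K. Miyazaki, {\it Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994).
\bibitem[N1]{N1} T. Nosaka, {\it Twisted cohomology pairings of knots I; diagrammatic computation}, arXiv:1602.01129.
\bibitem[N2]{N2} T. Nosaka, {\it Twisted cohomology pairings of knots II; to classical invariants}, arXiv:1602.01131.
\bibitem[N3]{N3} T. Nosaka, {\it Twisted cohomology pairings of knots III; triple cup products}, arXiv:1808.08532.
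\bibitem[N4]{N4} T. Nosaka, {\it Meta-nilpotent knot invariants and symplectic automorphism groups of free nilpotent groups}, arXiv:2105.14414.
\bibitem[OSS]{OSS} C. Okonek, M. Schneider, H. Spindler, {\it Vector bundles on complex projective spaces}, Birkh\"auser, 1980.
\bibitem[PP]{PP} J. Park, M. Powell, {\it A ribbon obstruction and derivatives of knots}, Israel J. Math. 250 (2022).
\bibitem[RS]{RS} K. Roggenkamp, L. Scott, {\it Isomorphisms of $p$-adic group rings}, Ann. of Math. 126 (1987).
\bibitem[Ros]{Ros} J. E. Roseblade, {\it Group rings of polycyclic groups}, J. Pure Appl. Algebra 3 (1973).
\bibitem[Ser]{Ser} J.-P. Serre, {\it Galois cohomology}, Springer, 1997.
\bibitem[Sta]{Sta} J. Stallings, {\it Homology and central series of groups}, J. Algebra 2 (1965).
\bibitem[Tro]{Tro} H. F. Trotter, {\it On $S$-equivalence of Seifert matrices}, Invent. Math. 20 (1973).
\end{thebibliography}
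\end{document}
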